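\documentclass[11pt, letterpaper]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}[1]{\widetilde{O}\left(#1\right)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\onev}{\mathbf{1}}
\newcommand{\zerov}{\mathbf{0}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\cng}{\mathrm{cong}}
\newcommand{\Reff}{R_{\mathit{eff}}}
\newcommand{\vphi}{\boldsymbol{\phi}}
\newcommand{\vxi}{\boldsymbol{\xi}}
\newcommand{\vmu}{\boldsymbol{\mu}}
\newcommand{\vpi}{\boldsymbol{\pi}}
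\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\dd}{\boldsymbol{d}}
\newcommand{\ff}{\boldsymbol{f}}
\newcommand{\vv}{\boldsymbol{v}}
\newcommand{\xx}{\boldsymbol{x}}
\newcommand{\yy}{\boldsymbol{y}}
\newcommand{\GG}{\boldsymbol{\Gamma}}
\newcommand{\PPhi}{\boldsymbol{\Phi}}
\newcommand{\HH}{\boldsymbol{H}}
\newcommand{\II}{\boldsymbol{I}}
\newcommand{\LL}{\boldsymbol{L}}
\newcommand{\MM}{\boldsymbol{M}}
\newcommand{\PP}{\boldsymbol{P}}
\newcommand{\XX}{\boldsymbol{X}}
\newcommand{\YY}{\boldsymbol{Y}}
\newcommand{\ZZ}{\boldsymbol{Z}}

\title{Deterministic Effective Resistances and Escape Probabilities\\ by Hierarchical Congestion Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic $m^{1+o(1)}\eps^{-2}$ time algorithm that approximates the effective resistances of all edges of a graph with polynomially bounded weights within a factor of $1\pm\eps$. This answers a question of [van den Brand et al., 2023]. On sparse graphs, earlier deterministic methods need quadratic time. The algorithm also applies to Eulerian directed graphs, and it builds a data structure of size $\widetilde{O}(n\eps^{-2})$ that answers resistance queries for all pairs of vertices. Given any three vertices, the same data structure returns, up to an additive $\eps$, the probability that a random walk from the first reaches the second before the third. We know of no earlier data structure of this size for such queries, even a randomized one.

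Our approach builds on the electrical flow localization of [Axiotis-M\k{a}dry-Vladu, 2021], where demands are projected onto a terminal set that keeps random walks from congesting any vertex. We extend one such set to a hierarchy of polylogarithmic depth and logarithmic total congestion. In the coordinates that this hierarchy defines, every $s$-$t$ potential has small $\ell_1$ norm, so a fixed deterministic sketch can replace the Johnson-Lindenstrauss projection.
\end{abstract}

\tableofcontents

\section{Introduction}

Effective resistances are among the basic quantities of algorithmic spectral graph theory. They determine the sampling probabilities in spectral sparsification, the marginals of random spanning trees, the commute times of random walks, and the leverage scores used by interior point methods for flow problems~\cite{SS11,DKP17,CKP16,BLL21}. Spielman and Srivastava~\cite{SS11} showed that all of them can be approximated by solving $O(\eps^{-2}\log n)$ Laplacian systems with \emph{random} right-hand sides. Much of the surrounding toolkit has since been derandomized. There are now deterministic almost-linear time algorithms for expander decomposition and Laplacian systems~\cite{CGL20}, for directed Laplacian systems~\cite{KMP22}, and for minimum cost flow~\cite{BCK23}. Effective resistances have remained an exception, and van den Brand et al.~\cite[Section 1.1]{BCK23} pose their deterministic estimation to accuracy $1/\poly\log n$ as an open problem. A deterministic solver does not settle it directly: the solver only multiplies vectors by the inverse of the Laplacian, and a few fixed products reveal little about the diagonal of a general matrix.

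In this paper, we solve this problem by a deterministic reduction to $\tO{\eps^{-2}}$ Laplacian systems. The resulting approximation of the inverse also satisfies a stronger error bound than the one known for random projections.

\subsection{Previous work}

The algorithm of~\cite{SS11} embeds the vertices in $O(\eps^{-2}\log n)$ dimensions so that squared distances approximate effective resistances. Cohen et al.~\cite{CKP16} extended the embedding to commute times in directed graphs. Later works estimated resistances through approximate Schur complements~\cite{DKP17}, short cycle decompositions~\cite{CGP18}, and, on expanders, short random walks~\cite{LS23,PSYZ26}. All of these algorithms are randomized.

Deterministically, one can invert the Laplacian in matrix multiplication time, or solve $n$ systems in time $nm^{1+o(1)}$~\cite{CGL20}. Recently, Li and Vaughn~\cite{LV26} gave a deterministic $(1\pm\eps)$-spectral sparsification algorithm with running time $m^{1+o(1)}+\tO{n^2\eps^{-9/2}}$. Solving $n$ systems on their sparsifier estimates all resistances in time $m^{1+o(1)}+n^{2+o(1)}\eps^{-O(1)}$. This is the best deterministic bound that we know for general graphs, and it is quadratic on sparse ones. In numerical linear algebra, \emph{probing} methods estimate the diagonal of an inverse from structured right-hand sides~\cite{BKS07,TS12}. Their accuracy depends on the decay of the off-diagonal entries, which fails for general Laplacians.

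Less is known about the \emph{escape probability} that a walk from $x$ reaches $s$ before $t$. For fixed $s$ and $t$, one Laplacian system gives it for all $x$~\cite{CKP16}. When all three vertices are part of the query, the embedding of~\cite{SS11} guarantees an error of only $O(\eps)\sqrt{\Reff(x,t)/\Reff(s,t)}$. This says nothing when $x$ is far from a close pair $s,t$.

The structure that we exploit is known as \emph{localization}. Schild, Rao and Srivastava~\cite{SRS18} used Schur complements to show that the electrical flow between the endpoints of an average edge has polylogarithmic $\ell_1$ norm. Gao, Liu and Peng~\cite{GLP21} introduced congestion reduction subsets in order to maintain sketches of an electrical flow. Axiotis, M\k{a}dry and Vladu~\cite{AMV21} showed that such subsets localize the flow of a general demand, and used this to speed up minimum cost flow. Their argument is the starting point of ours.

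\subsection{Our result}

All graphs in this paper are strongly connected and \emph{Eulerian}: the weighted in-degree and out-degree of every vertex are equal. This includes all connected undirected graphs. It also includes every irreducible Markov chain that is presented by its stationary flow on each arc. We assume that the weights and $1/\eps$ are polynomially bounded.

\begin{theorem}\label{thm:main}
Given an Eulerian graph $G(V,E)$ and $\eps\in(0,1/2]$, there is a deterministic algorithm that runs in time $m^{1+o(1)}\eps^{-2}$ and builds a data structure of size $\tO{n\eps^{-2}}$. For any vertices $s\neq t$, the data structure returns each of the following in time $\tO{\eps^{-2}}$:
\begin{enumerate}
\item the effective resistance and the commute time between $s$ and $t$, within a factor of $1\pm\eps$;
\item for any vertex $x$, the probability that a random walk from $x$ reaches $s$ before $t$, up to an additive $\eps$;
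\item the expected hitting time from $s$ to $t$, up to an additive $\eps$ times the commute time;
\item if $G$ is undirected, for any edge $e$ given with its weight, the value on $e$ of the unit $s$-$t$ electrical flow, up to an additive $\eps$.
\end{enumerate}
In particular, the effective resistances of all edges can be approximated deterministically in time $m^{1+o(1)}\eps^{-2}$.
\end{theorem}

To our knowledge, items 2--4 are new even for randomized algorithms. All four items follow from one low-rank approximation of the inverse of the Laplacian $\LL$. We write $\osc(\vphi)=\max_v\phi_v-\min_v\phi_v$.

\begin{theorem}\label{thm:lowrank}
Given an Eulerian graph $G(V,E)$, a vertex $z$ and $\eps\in(0,1)$, there is a deterministic algorithm that computes matrices $\XX,\YY\in\R^{n\times r}$ with $r=O(\eps^{-2}\log^{10}n)$ and the following property. For every $\vphi\in\R^n$, with $\dd=\LL\vphi$,
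\[
\left\|\XX\YY^\top\dd-(\vphi-\phi_z\onev)\right\|_\infty\leq\eps\cdot|\supp(\dd)|\cdot\osc(\vphi)\,.
\]
The algorithm solves $\tO{\eps^{-2}}$ Laplacian systems on graphs with $O(m)$ arcs, which are undirected if $G$ is, and takes $\tO{m\eps^{-2}}$ additional time.
\end{theorem}

The rank is optimal up to logarithmic factors for $\eps\in[n^{-1/2},1/10]$. Indeed, on a star with center $z$, the theorem yields a matrix of rank $r$ that is entrywise within $2\eps$ of the identity, and such a matrix has rank $\Omega(\eps^{-2}\log n/\log(1/\eps))$~\cite{Alo09}. Theorem~\ref{thm:lowrank} also handles queries that involve more than two terminals.

\begin{corollary}\label{cor:sets}
Given $k\leq n$ and $\eps\in(0,1)$, a deterministic preprocessing of $G$ in time $m^{1+o(1)}k^2\eps^{-2}$ supports the following query in time $\tO{k^4\eps^{-2}}$. For a vertex $x$ and a nonempty set $S$ of at most $k$ vertices, return the distribution of the first vertex of $S$ visited by a random walk from $x$, up to an $\ell_1$ error of $\eps$.
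\end{corollary}

\subsection{High level overview of our approach}

We first recall the idea that we take from~\cite{AMV21}. Fix a set $C$ of terminals. The potential induced by a demand splits into two parts. One routes the demand to $C$, and the other routes the resulting \emph{demand projection} between the terminals. The first part is local: its effect on an edge is bounded by the probability that a random walk from the demand reaches that edge before $C$~\cite[Lemma 4.4]{AMV21}. Suppose that $C$ is a congestion reduction subset, meaning that few of the walks started from all over the graph visit any one vertex. Then these probabilities have a small sum, and the first part can be discarded~\cite[Lemma 4.3]{AMV21}. We use a bound of the same kind for another purpose: it is an $\ell_1$ bound, and vectors of small $\ell_1$ norm can be sketched deterministically.

\paragraph{Sketching without randomness.}
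No fixed matrix with few rows preserves all inner products up to an error of $\delta\|\xx\|_2\|\yy\|_2$. However, there is an explicit matrix $\PPhi$ with $\tO{\delta^{-2}}$ rows such that
\begin{equation}\label{eq:sketch}
\left|\langle\PPhi\xx,\PPhi\yy\rangle-\langle\xx,\yy\rangle\right|\leq\delta\|\xx\|_1\|\yy\|_1\qquad\text{for all $\xx,\yy\in\R^n$}
\end{equation}
(see~\cite{NNW14}). The inner products used in~\cite{SS11} are between electrical flows, whose $\ell_1$ norms can exceed their $\ell_2$ norms by a polynomial factor. We therefore need different coordinates.

\paragraph{Localization at every level.}
Consider a chain of terminal sets $\{z\}=C_0\subset C_1\subset\dots\subset C_T=V$, with \emph{batches} $F_i=C_{i+1}\setminus C_i$. Let $\GG^C$ be the inverse of the Laplacian with $C$ grounded. Projecting $\onev_x$ onto each set in turn gives
\[
\left(\GG^{C_0}\dd\right)_x=\sum_{i<T}\ \sum_{c\in F_i}p_c^{C_{i+1}}(x)\cdot\left(\GG^{C_i}\dd\right)_c\,,
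\]
where $p_c^{C}(x)$ is the probability that a walk from $x$ first meets $C$ at $c$. Each level is an inner product whose first factor has $\ell_1$ norm at most $1$. For $\dd=\onev_s-\onev_t$, localization bounds the $c$-th entry of the second factor by $\Reff(s,t)$ times the probability that a walk from $c$ meets $\{s,t\}$ before $C_i$. Thus (\ref{eq:sketch}) applies as soon as the walks started from each batch put little congestion on \emph{every} vertex of the graph.

\paragraph{Congestion reduction at every level.}
A natural attempt is to apply the construction of~\cite{GLP21} recursively to Schur complements. This controls the congestion only on vertices that have not yet been eliminated. For example, once the center of a star is eliminated, the walk from every leaf still passes through it. We instead build the chain starting from $C_0$. Start one walk at each vertex, and let $\kappa$ be the largest expected number of walks that visit a non-terminal. We only add batches in which each new terminal absorbs $\Omega(\kappa)$ of these walks. If the walks from such a batch put congestion $K$ on a vertex $s$, then $\Omega(K\kappa)$ of the original walks visit $s$, and so $K=O(1)$. Moreover, adding the batch removes an $\Omega(K)$ fraction of the expected time that the walks spend at $s$. This time lies in a polynomial range, so the congestion on $s$ summed over \emph{all} levels is $O(\log n)$.

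\paragraph{Few batches.}
The same bound limits the depth. Among the vertices that we are currently trying to decongest, each batch puts congestion $\Omega(1/\log^2n)$ on an average one. Such a batch is an approximate independent set in the matrix of hitting probabilities. We find it by repeated halving, and evaluate each candidate split by solving a Laplacian system. This part follows the style of parallel set cover algorithms~\cite{BRS94} and of Luby's derandomization technique~\cite{Lub93}.

\paragraph{Computing hitting probabilities.}
To multiply by the matrix of hitting probabilities, we need a constant factor estimate of the diagonal of $\GG^C$. This is a coarse version of the problem we started from. We avoid the circularity by treating one scale at a time. If the relevant diagonal entries are all about $\Delta$, we ground their vertices with conductance about $1/\Delta$ and remove these connections in almost independent groups. Each removal again contributes an inner product of vectors with small $\ell_1$ norm.

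\section{Preliminaries}\label{sec:prelim}

\subsection{General}

The graph $G(V,E)$ has $n\geq2$ vertices and $m$ arcs, with weights $w_{uv}\in[1,W]$ and $W\leq\poly(n)$. Parallel arcs are merged, and $w_{uv}=0$ if there is no arc from $u$ to $v$. An undirected edge stands for two opposite arcs of the same weight. We let $\deg(u)=\sum_vw_{uv}$.

We write $\onev_S$ for the indicator vector of a set $S$ and $\II_S$ for the corresponding diagonal matrix. Inequalities between vectors or matrices are entrywise. The notation $\tO{\cdot}$ hides factors polylogarithmic in $n$, and running times count arithmetic operations. The proofs of the standard statements in this section appear in Appendix~\ref{sec:aux}.

\subsection{Electrical flows}

The Laplacian is defined by $(\LL\vphi)_u=\sum_vw_{uv}(\phi_u-\phi_v)$. Since $G$ is Eulerian, $\LL^\top$ is the Laplacian of the reversed graph, and
\begin{equation}\label{eq:energy}
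\vphi^\top\LL\vphi=\frac12\sum_{u,v}w_{uv}(\phi_u-\phi_v)^2\,.
\end{equation}
The kernel of $\LL$ consists of the constant vectors. Its image consists of the \emph{demands}, that is, the vectors whose entries sum to zero. We say that $\vphi$ is \emph{harmonic} at $u$ if $(\LL\vphi)_u=0$.

\begin{definition}[Effective resistance]
For $s\neq t$, let $\vphi$ be any solution of $\LL\vphi=\onev_s-\onev_t$. Then $\Reff(s,t)=\phi_s-\phi_t$. If $G$ is undirected, the unit $s$-$t$ electrical flow on the edge $(u,v)$ is $w_{uv}(\phi_u-\phi_v)$.
\end{definition}

\subsection{Random walks}

A random walk moves from $u$ to $v$ with probability $w_{uv}/\deg(u)$. Its starting vertex counts as visited. Terminal sets $C\subseteq V$ are always nonempty.

\begin{definition}[Hitting probabilities and demand projection~\cite{GLP21,AMV21}]
For $c\in C$, let $p_c^C(x)$ be the probability that $c$ is the first vertex of $C$ visited by a walk from $x$. The projection of $\dd\in\R^n$ onto $C$ is given by $\pi_c^C(\dd)=\sum_xd_x\,p_c^C(x)$.
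\end{definition}

\begin{definition}[Congestion]
Let $h^C(x,s)=p_s^{C\cup\{s\}}(x)$ if $s\notin C$, and $h^C(x,s)=0$ if $s\in C$. The congestion that a set $F\subseteq V$ puts on $s$ is
\[
\cng^C(F,s)=\sum_{x\in F}h^C(x,s)\,.
\]
We abbreviate $N^C(s)=\cng^C(V,s)$.
\end{definition}

Congestion can only decrease when $C$ grows or $F$ shrinks. It is at least $1$ when $s\in F\setminus C$.

If $\vphi$ is harmonic outside $C$, then $\phi_x=\sum_{c\in C}p_c^C(x)\phi_c$ for all $x$. In particular, a solution of $\LL\vphi=\onev_s-\onev_t$ satisfies
\begin{equation}\label{eq:escape}
\phi_x=\phi_t+\Reff(s,t)\cdot p_s^{\{s,t\}}(x)\qquad\text{and}\qquad\osc(\vphi)=\Reff(s,t)\,.
\end{equation}

\begin{definition}[Green's function]
For $U=V\setminus C$, let $\GG^C$ be the matrix $\LL_{UU}^{-1}$, padded with zeros to size $n\times n$. Equivalently, $\deg(s)\,\Gamma^C(x,s)$ is the expected number of visits to $s$ by a walk from $x$ before it reaches $C$.
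\end{definition}

\begin{fact}\label{fact:green}
Let $s\notin C$, $F\subseteq V\setminus C$, $x\in V$ and $\vphi\in\R^n$. Then:
\begin{enumerate}
\item[(a)] $\Gamma^C(x,s)=h^C(x,s)\,\Gamma^C(s,s)$, and $1/(nW)\leq\Gamma^C(s,s)\leq2n$.
\item[(b)] $\Gamma^C(x,s)=\Gamma^{C\cup F}(x,s)+\sum_{c\in F}p_c^{C\cup F}(x)\,\Gamma^C(c,s)$.
\item[(c)] $p_c^C(x)=\sum_u\Gamma^C(x,u)\,w_{uc}$ if $x\notin C$ and $c\in C$.
\item[(d)] $(\GG^C\LL\vphi)_x=\phi_x-\sum_{c\in C}p_c^C(x)\,\phi_c$.
\end{enumerate}
\end{fact}

\subsection{Linear systems and hashing}

A \emph{grounded Laplacian} is a matrix $\MM=\LL_{UU}+\mathrm{diag}(\vmu)$, where $U\subsetneq V$, $\vmu\geq\zerov$, and the nonzero entries of $\vmu$ lie between $1/\poly(n)$ and $\poly(n)$.

\begin{fact}\label{fact:grounded}
The inverse of a grounded Laplacian is nonnegative, and its entries are nonincreasing in $\vmu$. The largest entry of each of its columns is on the diagonal. Moreover, $\MM^{-1}\vmu\leq\onev$ and $\vmu^\top\MM^{-1}\leq\onev^\top$.
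\end{fact}

A \emph{solve} is the computation of $\MM^{-1}\bb$ or $\MM^{-\top}\bb$, for a grounded Laplacian $\MM$ and a polynomially bounded $\bb$, with additive error $n^{-c_0}$ in each entry. Here $c_0$ is a constant that we take sufficiently large. All our comparisons leave room for this error. By Fact~\ref{fact:green}(c), one solve also computes a projection $\vpi^C(\dd)$, or a vector of the form $\left(\sum_{c\in C}p_c^C(x)f_c\right)_{x\in V}$.

\begin{lemma}[\cite{CGL20,KMP22}]\label{lem:solve}
A solve reduces to one Laplacian system on an Eulerian graph with $O(m)$ arcs, which is undirected if $G$ is. It can be performed deterministically in time $m^{1+o(1)}$.
\end{lemma}

All of our derandomization uses the following construction from Reed-Solomon codes~\cite{KS64,AGHP92,NNW14}.

\begin{lemma}[$\delta$-family]\label{lem:hash}
For any $\delta\in(0,1)$ there is a $q=O(\delta^{-1}\log n)$ for which we can construct the following in time $\tO{nq^2}$:
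\begin{itemize}
\item $q$ colorings of $V$ with $q$ colors, such that any two distinct vertices have the same color in at most a $\delta$ fraction of them;
\item $q^2$ bipartitions of $V$, such that any two distinct vertices are on the same side in at most a $(1+\delta)/2$ fraction of them;
\item a matrix $\PPhi\in[0,1]^{q^2\times n}$ that satisfies (\ref{eq:sketch}).
\end{itemize}
\end{lemma}

\section{A Low-Rank Inverse from a Congestion Reduction Hierarchy}\label{sec:lowrank}

In this section we derive all our results from the existence of a shallow hierarchy of terminal sets with low congestion.

\subsection{The hierarchy}

\begin{definition}[Congestion reduction hierarchy]\label{def:hierarchy}
A \emph{$(T,K)$-congestion reduction hierarchy} rooted at $z$ is a chain $\{z\}=C_0\subset C_1\subset\dots\subset C_T=V$ whose batches $F_i=C_{i+1}\setminus C_i$ satisfy
\[
\sum_{i<T}\cng^{C_i}(F_i,s)\leq K\qquad\text{for every $s\in V$.}
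\]
\end{definition}

We prove the following lemma in Section~\ref{sec:hierarchy}.

\begin{lemma}[Efficient hierarchy]\label{lem:hierarchy}
For any root $z$, a $(T,K)$-congestion reduction hierarchy with $T=O(\log^6n)$ and $K=O(\log n)$ can be computed deterministically with $\tO{1}$ solves and $\tO{m}$ additional time.
\end{lemma}

\subsection{Localizing potentials}

The next lemma is a version of~\cite[Lemma 4.4]{AMV21} for vertex potentials. Its proof does not need the graph to be undirected.

\begin{lemma}[Localization lemma]\label{lem:local}
Let $\vphi\in\R^n$, $\dd=\LL\vphi$ and $S=\supp(\dd)$. For any terminal set $C$ and any $F\subseteq V$,
\[
\left\|\II_F\GG^C\dd\right\|_1\leq\osc(\vphi)\cdot\sum_{s\in S}\cng^C(F,s)\,.
\]
\end{lemma}

\begin{proof}
Let $\vxi=\GG^C\dd$. By Fact~\ref{fact:green}(d), each entry of $\vxi$ is the difference between an entry of $\vphi$ and an average of entries of $\vphi$. Hence $\|\vxi\|_\infty\leq\osc(\vphi)$. In addition, $\vxi$ vanishes on $C$ and is harmonic outside $C\cup S$. So for every $x$,
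\[
|\xi_x|=\Big|\sum_{s\in S\setminus C}p_s^{C\cup S}(x)\,\xi_s\Big|\leq\osc(\vphi)\sum_{s\in S}h^C(x,s)\,.
\]
Summing over $x\in F$ gives the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lowrank}}

We compute a hierarchy with Lemma~\ref{lem:hierarchy}, and take the matrix $\PPhi$ of the $\delta$-family for $\delta=\eps/(2K)$. Let $\PP_i$ be the $n\times n$ matrix with $P_i(x,c)=p_c^{C_{i+1}}(x)$ for $c\in F_i$, and with zeros in all other columns. We define $\XX$ and $\YY$ by concatenating the blocks
\[
\XX_i=\PP_i\PPhi^\top\qquad\text{and}\qquad\YY_i=\left(\PPhi\II_{F_i}\GG^{C_i}\right)^\top\qquad\text{for $i=0,\dots,T-1$.}
\]

\paragraph{Correctness.}
Fact~\ref{fact:green}(b) states that $\GG^{C_i}-\GG^{C_{i+1}}=\PP_i\II_{F_i}\GG^{C_i}$, and $\GG^{C_T}$ is zero. By Fact~\ref{fact:green}(d) and telescoping,
\[
\phi_x-\phi_z=\left(\GG^{C_0}\dd\right)_x=\sum_{i<T}\left\langle\PP_i^\top\onev_x,\ \II_{F_i}\GG^{C_i}\dd\right\rangle\,.
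\]
The entry $(\XX\YY^\top\dd)_x$ is the same sum, with $\PPhi$ applied to both sides of every inner product. Note that $\|\PP_i^\top\onev_x\|_1\leq1$. By (\ref{eq:sketch}), Lemma~\ref{lem:local} and Definition~\ref{def:hierarchy}, the two sums differ by at most
\[
\delta\sum_{i<T}\left\|\II_{F_i}\GG^{C_i}\dd\right\|_1\leq\delta\cdot\osc(\vphi)\sum_{s\in\supp(\dd)}\ \sum_{i<T}\cng^{C_i}(F_i,s)\leq\frac\eps2\cdot|\supp(\dd)|\cdot\osc(\vphi)\,.
\]
It remains to account for the error of the solves. The entries of $\XX$ and $\YY$ and the rank $r$ are polynomially bounded, and $\|\dd\|_1\leq n^2W\osc(\vphi)$. For $c_0$ large enough, this error therefore changes each entry of $\XX\YY^\top\dd$ by at most $\frac\eps2\osc(\vphi)$. This suffices if $\dd\neq\zerov$, and the case $\dd=\zerov$ is trivial.

\paragraph{Runtime.}
The number of columns is $r=Tq^2=O(TK^2\eps^{-2}\log^2n)=O(\eps^{-2}\log^{10}n)$. Each column of $\XX$ or $\YY$ takes one solve and $O(m)$ additional time. \qed

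\subsection{Proof of Theorem~\ref{thm:main}}

We apply Theorem~\ref{thm:lowrank} with error $\eps'=\eps/10$, both to $G$ and to its reverse. By Lemma~\ref{lem:solve} this takes time $m^{1+o(1)}\eps^{-2}$. Let $\LL\vphi=\onev_s-\onev_t$ and $\widetilde\vphi=\XX\YY^\top(\onev_s-\onev_t)$. Any entry of $\widetilde\vphi$ can be evaluated in time $O(r)$. By (\ref{eq:escape}), all $x,y\in V$ satisfy
\begin{equation}\label{eq:voltage}
\left|(\widetilde\phi_x-\widetilde\phi_y)-(\phi_x-\phi_y)\right|\leq4\eps'\Reff(s,t)\,.
\end{equation}

\paragraph{Resistances and escape probabilities.}
By (\ref{eq:voltage}), $\widetilde\phi_s-\widetilde\phi_t$ is within a factor of $1\pm4\eps'$ of $\Reff(s,t)$. By (\ref{eq:escape}) and (\ref{eq:voltage}), the ratio $(\widetilde\phi_x-\widetilde\phi_t)/(\widetilde\phi_s-\widetilde\phi_t)$ is within $8\eps'/(1-4\eps')\leq\eps$ of $p_s^{\{s,t\}}(x)$.

\paragraph{Hitting and commute times.}
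Let $y_x=\Gamma^{\{t\}}(s,x)$, so that the expected hitting time from $s$ to $t$ is $\sum_x\deg(x)y_x$. We have $\LL^\top\yy=\onev_s-\onev_t$ and $y_t=0$. Also, $y_s=\Gamma^{\{t\}}(s,s)=\Reff(s,t)$, because $\GG^{\{t\}}\onev_s$ solves $\LL\vphi=\onev_s-\onev_t$. Let $\yy'$ be the analogous vector with $s$ and $t$ exchanged. Then $\yy+\yy'$ lies in the kernel of $\LL^\top$, so all of its entries equal $\Reff(s,t)$. The commute time is thus $\Reff(s,t)\sum_x\deg(x)$, which completes item 1.

For item 3, we apply (\ref{eq:voltage}) in the reversed graph and sum the estimates of $y_x-y_t$ with weights $\deg(x)$. The error is at most $4\eps'$ times the commute time. The sum takes time $O(r)$ if we precompute the degree-weighted sum of the rows of $\XX$ for the reversed graph.

\paragraph{Electrical flows.}
Suppose that $G$ is undirected and $e=(u,v)$. By the symmetry of $\LL$, the flow on $e$ is $w_{uv}$ times the potential difference between $s$ and $t$ under the demand $\onev_u-\onev_v$. Applying (\ref{eq:voltage}) to this demand gives an error of at most $4\eps'w_{uv}\Reff(u,v)\leq\eps$. \qed

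\subsection{Proof of Corollary~\ref{cor:sets}}

We apply Theorem~\ref{thm:lowrank} with error $\eps/(8k)$, and let $\ZZ=\XX\YY^\top$ and $\sigma=\eps/4$. The vectors $\vphi$ that are harmonic outside $S$ correspond bijectively to the pairs $(\dd,a)=(\LL\vphi,\phi_z)$, where $\dd$ is a demand supported on $S$ and $a\in\R$. Every such vector attains its largest absolute value on $S$. Since $\osc(\vphi)\leq2\|\vphi\|_\infty$, it satisfies
\begin{equation}\label{eq:dirichlet}
\|\ZZ\dd+a\onev-\vphi\|_\infty\leq\sigma\|\vphi\|_\infty\,.
\end{equation}
Consider the linear map that sends $(\dd,a)$ to the restriction $\ff$ of $\ZZ\dd+a\onev$ to $S$. By (\ref{eq:dirichlet}), $\|\vphi\|_\infty\leq\|\ff\|_\infty/(1-\sigma)\leq2\|\ff\|_\infty$. The map is therefore injective. As both spaces have dimension $|S|$, it is invertible. We may thus define $\widetilde{\boldsymbol p}\in\R^S$ by requiring that $\langle\widetilde{\boldsymbol p},\ff\rangle=(\ZZ\dd)_x+a$ for all $\ff$. Using (\ref{eq:dirichlet}) once at $x$ and once on $S$, we get
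\[
\Big|\langle\widetilde{\boldsymbol p},\ff\rangle-\sum_{s\in S}p_s^S(x)f_s\Big|\leq\left|(\ZZ\dd)_x+a-\phi_x\right|+\sum_{s\in S}p_s^S(x)\,|\phi_s-f_s|\leq2\sigma\|\vphi\|_\infty\leq\eps\|\ff\|_\infty\,.
\]
This holds for every $\ff$, so $\widetilde{\boldsymbol p}$ has $\ell_1$ error at most $\eps$. Computing it takes $O(k^2)$ entries of $\ZZ$ and one linear system of size $O(k)$. The total time is $O(k^2r+k^3)=\tO{k^4\eps^{-2}}$. \qed

\section{An Efficient Congestion Reduction Hierarchy}\label{sec:hierarchy}

In this section we prove Lemma~\ref{lem:hierarchy}. We rely on the following lemma, whose proof in Section~\ref{sec:diagonal} does not use the hierarchy.

\begin{lemma}[Diagonal estimation]\label{lem:diag}
Given a terminal set $C$, we can deterministically compute numbers $\gamma_s\in[0.9,1.1]\cdot\Gamma^C(s,s)$ for all $s\notin C$, with $\tO{1}$ solves and $\tO{m}$ additional time.
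\end{lemma}

Given these estimates, we set $H(x,s)=\frac43\Gamma^C(x,s)/\gamma_s$ for $s\notin C$. By Fact~\ref{fact:green}(a),
\begin{equation}\label{eq:H}
1.2\,h^C(x,s)\leq H(x,s)\leq1.5\,h^C(x,s)\,.
\end{equation}
We never form $\HH$ explicitly, but one solve multiplies a vector by $\HH$ or $\HH^\top$. In particular, for any set $A$, one solve gives for all $s\in A\setminus C$ an estimate
\begin{equation}\label{eq:congest}
\cng^C(A,s)\leq\widetilde\cng(A,s)\leq2\,\cng^C(A,s)\,.
\end{equation}
The additive error of the solve is absorbed here because these congestions are at least $1$.

\subsection{Heavy batches}

\begin{definition}[Heavy batch]
Let $F\subseteq V\setminus C$. The \emph{load} of $c\in F$ is $\pi_c^{C\cup F}(\onev)$. We call $F$ a \emph{heavy batch for $C$} if every $c\in F$ has load at least $\frac1{16}\max_sN^C(s)$.
\end{definition}

The load of $c$ is at most $N^C(c)$, and it can only increase when other vertices are removed from $F$. Let $a^C(s)=\sum_x\Gamma^C(x,s)$. For $s\notin C$, Fact~\ref{fact:green}(a) gives $a^C(s)=N^C(s)\,\Gamma^C(s,s)$. Summing Fact~\ref{fact:green}(b) over $x$ and dividing by $\Gamma^C(s,s)$, we obtain the identity on which the construction is based:
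\begin{equation}\label{eq:load}
\sum_{c\in F}\pi_c^{C\cup F}(\onev)\cdot h^C(c,s)=N^C(s)\left(1-\frac{a^{C\cup F}(s)}{a^C(s)}\right)\qquad\text{for all $s\notin C$.}
\end{equation}

\begin{lemma}[Heavy batches have low congestion]\label{lem:heavy}
Let $C_0\subset C_1\subset\dots\subset C_j$ be terminal sets such that each $F_i=C_{i+1}\setminus C_i$ is a heavy batch for $C_i$. Then every $s\in V$ satisfies
\[
\sum_{i<j}\cng^{C_i}(F_i,s)\leq K:=16\left(1+\ln(2n^3W)\right)\,.
\]
\end{lemma}

\begin{proof}
The terms with $s\in C_i$ are zero. For the others, (\ref{eq:load}) and heaviness give
\[
\cng^{C_i}(F_i,s)\leq16\left(1-\frac{a^{C_{i+1}}(s)}{a^{C_i}(s)}\right)\,.
\]
At most one term has $s\in F_i$, and it is at most $16$. Each term with $s\notin C_{i+1}$ is at most $16\ln\left(a^{C_i}(s)/a^{C_{i+1}}(s)\right)$, and these bounds telescope. Finally, Fact~\ref{fact:green}(a) shows that $1/(nW)\leq a^C(s)\leq2n^2$ whenever $s\notin C$.
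\end{proof}

The same identity shows that a vertex keeps a large load if the rest of its batch rarely reaches it.

\begin{lemma}\label{lem:independent}
Suppose that $N^C(s)\leq\kappa$ for all $s$. For any $D\subseteq V\setminus C$ and $c\in D$,
\[
\pi_c^{C\cup D}(\onev)\geq N^C(c)-\kappa\cdot\cng^C(D\setminus\{c\},c)\,.
\]
\end{lemma}

\begin{proof}
We apply (\ref{eq:load}) with $F=D$ and $s=c$. The right-hand side equals $N^C(c)$. On the left-hand side, $h^C(c,c)=1$, and the load of each other vertex is at most $\kappa$.
\end{proof}

\subsection{Selecting a batch}

We now show how to find a heavy batch that puts a significant amount of congestion on a target set $B$.

\begin{lemma}[\textsc{Select}]\label{lem:select}
Let $\kappa,\theta\in[1,n]$ and $\emptyset\neq B\subseteq A\subseteq V\setminus C$. Suppose that
\begin{itemize}
\item $N^C(s)\leq\kappa$ for all $s\in V$, and $N^C(s)\geq\kappa/4$ for all $s\in A$;
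\item $\cng^C(A,s)\leq\theta$ for all $s\in A$, and $\cng^C(A,s)\geq\theta/4$ for all $s\in B$.
\end{itemize}
Then, with $\tO{1}$ solves and $\tO{m}$ additional time, we can deterministically find a heavy batch $F\subseteq A$ for $C$ such that
\[
\sum_{s\in B}\cng^C(F,s)=\Omega\left(|B|/\log^2n\right)\,.
\]
\end{lemma}

\begin{proof}
We weight each candidate by the congestion it puts on $B$. We then thin out the candidates by repeated halving, and finish with one coloring. Throughout the proof, $\eta=1/(100\log_2n)$.

\paragraph{Weights.}
For $c\in A$, let $\rho(c)$ be the computed value of $\sum_{s\in B}H(c,s)$, and let $\rho(J)=\sum_{c\in J}\rho(c)$. Let $J_0$ consist of the vertices $c\in A$ with $\rho(c)\geq1/(20n)$. By (\ref{eq:H}), the exact weights sum to at least $0.3\,\theta|B|$, and we discard a total of at most $0.05$. Allowing for the error of the solve, we have
\begin{equation}\label{eq:weights}
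\rho(J_0)\geq\theta|B|/5\,,\qquad\text{and}\qquad\rho(c)\leq2\sum_{s\in B}h^C(c,s)\leq2n\quad\text{for $c\in J_0$.}
\end{equation}
For $J\subseteq J_0$, define
\[
Q(J)=\sum_{c\in J}\rho(c)\sum_{c'\in J}H(c',c)\,.
\]
By (\ref{eq:H}), we have $\rho(J)\leq Q(J)\leq1.5\,\theta\rho(J)$, and the terms with $c'=c$ contribute at most $1.5\,\rho(J)$. For nonempty $J$ we thus have $1/(20n)\leq Q(J)\leq3n^3$. One solve therefore computes $Q(J)$ with relative error much smaller than $\eta$.

\paragraph{Halving.}
We start with $J=J_0$ and repeat the following step as long as the computed value of $Q(J)$ exceeds $1.5\,\rho(J)/\eta$. Each bipartition of the $\eta$-family splits $J$ into sets $J'$ and $J''$. On average over the family,
\[
Q(J')+Q(J'')\leq\frac{1+\eta}2\,Q(J)+0.75\,\rho(J)\leq\left(\frac12+1.25\,\eta\right)Q(J)\,,
\]
where we used that $\rho(J)\leq\eta Q(J)$. We try all the bipartitions and take the best one. It satisfies $Q(J')+Q(J'')\leq(\frac12+2\eta)Q(J)$, so both of its sides are nonempty. By the Cauchy-Schwarz inequality,
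\[
\frac{\rho(J')^2}{Q(J')}+\frac{\rho(J'')^2}{Q(J'')}\geq\frac{\rho(J)^2}{Q(J')+Q(J'')}\geq\frac2{1+4\eta}\cdot\frac{\rho(J)^2}{Q(J)}\,.
\]
We replace $J$ by the side with the larger computed value of $\rho^2/Q$. This ratio then decreases by a factor of at most $1+5\eta$.

Each step multiplies $Q(J)$ by at most $0.52$, so there are $O(\log n)$ steps. Overall, $\rho^2/Q$ decreases by a factor of $(1+5\eta)^{O(\log n)}=O(1)$. By (\ref{eq:weights}), the final set $J$ satisfies
\[
Q(J)\leq\frac{2\rho(J)}\eta\qquad\text{and}\qquad\rho(J)\geq\frac{\rho(J)^2}{Q(J)}=\Omega\left(\frac{\rho(J_0)^2}{Q(J_0)}\right)=\Omega\left(\frac{\rho(J_0)}\theta\right)=\Omega(|B|)\,.
\]

\paragraph{Coloring.}
We now take the colorings of the $(\eta/32)$-family, for which $q=O(\log^2n)$. For every color class $D\subseteq J$ of every coloring, we compute the loads $\pi_c^{C\cup D}(\onev)$ with one solve, and keep the vertices whose computed load is at least $\kappa/12$. Among the $q^2$ sets kept in this way, we return a set $F$ of largest weight $\rho(F)$. Its vertices have load at least $\kappa/16$ in $D$, and hence also in $F$. So $F$ is a heavy batch.

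To bound $\rho(F)$, let $D_c\subseteq J$ be the color class of $c$. On average over the colorings,
\[
\sum_{c\in J}\rho(c)\cdot\cng^C(D_c\setminus\{c\},c)\leq\frac\eta{32}\,Q(J)\leq\frac{\rho(J)}{16}\,.
\]
Fix a coloring that satisfies this bound. The vertices with $\cng^C(D_c\setminus\{c\},c)\leq1/8$ carry at least half of the weight of $J$. By Lemma~\ref{lem:independent}, each of them has load at least $\kappa/4-\kappa/8=\kappa/8$ in its class, so it is kept. It follows that $\rho(F)\geq\rho(J)/(2q)$. By (\ref{eq:weights}),
\[
\sum_{s\in B}\cng^C(F,s)\geq\frac{\rho(F)}2=\Omega\left(|B|/\log^2n\right)\,.
\]
Both families have polylogarithmic size, so the whole procedure uses $\tO{1}$ solves.
\end{proof}

\subsection{Proving Lemma~\ref{lem:hierarchy}}

The construction is given in Algorithm~\ref{alg:hierarchy}. Each iteration of its outer loop halves the largest congestion $N^C(s)$. The set $A$ contains the vertices for which this has not yet been achieved, and $B$ contains those among them that are most congested by $A$ itself.

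\begin{algorithm}[ht]
\caption{Congestion Reduction Hierarchy}\label{alg:hierarchy}
\begin{algorithmic}[1]
\Procedure{Hierarchy}{$G,z$}
\State $C=\{z\}$
\For{$\kappa=n,n/2,n/4,\dots$ while $\kappa\geq1$}
  \State $A=V\setminus C$
  \For{$\theta=n,n/2,n/4,\dots$ while $\theta\geq1$}
    \State $B=A$
    \While{$B\neq\emptyset$}
      \State Estimate the diagonal of $\GG^C$ \Comment{Lemma~\ref{lem:diag}}
      \State Remove from $A$ and $B$ all $s\in A$ with $\widetilde\cng(V,s)\leq\kappa/2$\label{line:A}
      \State Remove from $B$ all $s$ with $\widetilde\cng(A,s)\leq\theta/2$\label{line:B}
      \If{$B\neq\emptyset$}
        \State $F=\textsc{Select}(C,A,B,\kappa,\theta)$ \Comment{Lemma~\ref{lem:select}}
        \State Output $F$ as the next batch
        \State $C=C\cup F$, \ $A=A\setminus F$, \ $B=B\setminus F$
      \EndIf
    \EndWhile
  \EndFor
\EndFor
\EndProcedure
\end{algorithmic}
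\end{algorithm}

\paragraph{Correctness.}
We claim that the following invariants hold throughout the while loop:
\begin{enumerate}
\item $N^C(s)\leq\kappa$ for all $s$, and $N^C(s)\leq\kappa/2$ for all $s\notin A$.
\item $\cng^C(A,s)\leq\theta$ for all $s\in A$, and $\cng^C(A,s)\leq\theta/2$ for all $s\in A\setminus B$.
\end{enumerate}
The first one holds initially for $\kappa=n$, and the second one holds whenever a new iteration starts with $\theta=n$. Lines~\ref{line:A} and~\ref{line:B} preserve both by the lower bound in (\ref{eq:congest}). Adding a batch preserves both because congestion is monotone.

When $B$ becomes empty, the second invariant holds for the next value of $\theta$. For the last value we have $\theta/2<1$. Since $\cng^C(A,s)\geq1$ for every $s\in A$, the set $A$ is then empty, and the first invariant holds for the next value of $\kappa$. In the same way, after the last value of $\kappa$ we have $N^C(s)<1$ for all $s$, which means that $C=V$.

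By the upper bound in (\ref{eq:congest}), each vertex that stays in $A$ after line~\ref{line:A} has $N^C(s)>\kappa/4$. Likewise, each vertex that stays in $B$ after line~\ref{line:B} has $\cng^C(A,s)>\theta/4$. Thus the hypotheses of Lemma~\ref{lem:select} hold at every call, and all the batches are heavy. By Lemma~\ref{lem:heavy}, the total congestion on each vertex is at most $K=O(\log n)$ at all times.

\paragraph{Runtime.}
Fix $\kappa$, $\theta$ and an integer $j\geq0$, and consider the calls to \textsc{Select} with $2^j\leq|B|<2^{j+1}$. The set $B$ only shrinks, so all their target sets are contained in the first one. Each of these calls puts congestion $\Omega(2^j/\log^2n)$ on that set. By Lemma~\ref{lem:heavy}, the set receives at most $2^{j+1}K$ in total. So there are $O(K\log^2n)$ such calls. There are $O(\log^3n)$ triples $(\kappa,\theta,j)$, which gives $T=O(\log^6n)$. The while loop has $T+O(\log^2n)$ iterations in total, and each of them takes $\tO{1}$ solves and $\tO{m}$ additional time. \qed

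\section{Estimating the Diagonal of the Green's Function}\label{sec:diagonal}

It remains to prove Lemma~\ref{lem:diag}. We first estimate a set of diagonal entries for which a common upper bound is known. We then obtain such bounds from a sequence of more strongly grounded matrices.

\subsection{Estimating the entries of one scale}

The following proof uses almost independent sets in the manner of block Cholesky factorizations~\cite{KLP16,KMP22}. Here they are used to remove connections to the ground, and no Schur complement is formed.

\begin{lemma}\label{lem:scale}
Let $\MM$ be a grounded Laplacian on $U$, let $S\subseteq U$, and let $\Delta$ lie between $1/\poly(n)$ and $\poly(n)$. Suppose that $\MM^{-1}(s,s)\leq\Delta$ for all $s\in S$. Then we can deterministically estimate $\MM^{-1}(s,s)$ for all $s\in S$ up to an additive $\Delta/60$, with $\tO{1}$ solves and $\tO{m}$ additional time.
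\end{lemma}

\begin{proof}
Let $\nu=1/(8\Delta)$. We construct sets $S=S_0\supset S_1\supset\dots\supset S_k=\emptyset$, and write $D_j=S_j\setminus S_{j+1}$ and $\GG_j=(\MM+\nu\II_{S_j})^{-1}$. By Fact~\ref{fact:grounded},
\begin{equation}\label{eq:substochastic}
\nu\GG_j\onev_{S_j}\leq\onev\,,\qquad\nu\onev_{S_j}^\top\GG_j\leq\onev^\top\,,\qquad\text{and}\qquad\nu\Gamma_j(c,c)\leq1/8\quad\text{for $c\in S$.}
\end{equation}

\paragraph{Choosing the sets.}
Given $S_j\neq\emptyset$, we take the colorings of the $(1/16)$-family, for which $q=O(\log n)$. For every color class $D\subseteq S_j$ of every coloring, we compute $\nu\GG_j\onev_D$ and keep the vertices of $D$ whose computed entry is at most $3/8$. We let $D_j$ be a largest set kept in this way. Since $\GG_j$ is nonnegative,
\begin{equation}\label{eq:Dj}
\left(\nu\GG_j\onev_{D_j}\right)_c\leq1/2\qquad\text{for all $c\in D_j$.}
\end{equation}
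Fix $c\in S_j$ and consider its entry for its own color class. By (\ref{eq:substochastic}), the diagonal contributes at most $1/8$, and the other vertices contribute at most $1/16$ on average over the colorings. So the entry is at most $1/4$ in at least half of the colorings. Some coloring therefore keeps half of $S_j$, and $|D_j|\geq|S_j|/(2q)$. It follows that $k=O(\log^2n)$.

\paragraph{Bounding the $\ell_1$ norms.}
The inverses of $\GG_j$ and $\GG_{j+1}$ differ by $\nu\II_{D_j}$. Hence
\begin{equation}\label{eq:resolvent}
\GG_{j+1}-\GG_j=\nu\GG_{j+1}\II_{D_j}\GG_j=\nu\GG_j\II_{D_j}\GG_{j+1}\,.
\end{equation}
Let $\yy=\nu\GG_{j+1}\onev_{D_j}$, and let $\bar y$ be its largest entry on $D_j$. By (\ref{eq:resolvent}),
\[
\yy=\nu\GG_j\onev_{D_j}+\nu\GG_j\II_{D_j}\yy\leq(1+\bar y)\cdot\nu\GG_j\onev_{D_j}\,.
\]
On $D_j$, inequality (\ref{eq:Dj}) gives $\bar y\leq(1+\bar y)/2$, so $\bar y\leq1$. By (\ref{eq:substochastic}), we then have $\yy\leq2\cdot\onev$ on all of $U$.

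\paragraph{Sketching.}
Since $\GG_k=\MM^{-1}$, summing (\ref{eq:resolvent}) over $j$ shows that for $s\in S$,
\[
\MM^{-1}(s,s)=\left\langle\onev_s,\ \II_S\GG_0\onev_s\right\rangle+\sum_{j<k}\left\langle\nu\II_{D_j}\GG_{j+1}^\top\onev_s,\ \II_{D_j}\GG_j\onev_s\right\rangle\,.
\]
In each inner product, the first vector has $\ell_1$ norm at most $2$ by the bound on $\yy$. The second has $\ell_1$ norm at most $1/\nu=8\Delta$ by (\ref{eq:substochastic}). We apply to both vectors the matrix $\PPhi$ of the $\delta$-family with $\delta=1/(2000(k+1))$, restricted to the columns in $U$. By (\ref{eq:sketch}), the total error is at most $16\Delta(k+1)\delta=\Delta/125$, which leaves room for the error of the solves. The sketches for all $s$ are the columns of the matrices $\PPhi$, $\PPhi\II_S\GG_0$, $\nu\PPhi\II_{D_j}\GG_{j+1}^\top$ and $\PPhi\II_{D_j}\GG_j$. These have $\tO{1}$ rows in total, and each row takes at most one solve.
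\end{proof}

\subsection{Proof of Lemma~\ref{lem:diag}}

We use a chain of regularized matrices, as in~\cite{LMP13}. Let $U=V\setminus C$ and $\GG_{(\lambda)}=(\LL_{UU}+\lambda\II)^{-1}$. We start from $\lambda=10nW$, halve $\lambda$ until it is at most $1/(2n^2)$, and finally set $\lambda=0$. For each of these $O(\log n)$ values we compute estimates $\gamma_s\in[0.9,1.1]\cdot\Gamma_{(\lambda)}(s,s)$. For the first value, the estimate $1/\lambda$ suffices, because $1/(\deg(s)+\lambda)\leq\Gamma_{(\lambda)}(s,s)\leq1/\lambda$.

Let $\lambda'$ be the value that follows $\lambda$. We have $\GG_{(\lambda')}=\GG_{(\lambda)}+(\lambda-\lambda')\GG_{(\lambda')}\GG_{(\lambda)}$, and the largest entry of each column of $\GG_{(\lambda)}$ is on the diagonal. Therefore
\[
\Gamma_{(\lambda)}(s,s)\leq\Gamma_{(\lambda')}(s,s)\leq\left(1+(\lambda-\lambda')\left\|\GG_{(\lambda')}\onev\right\|_\infty\right)\Gamma_{(\lambda)}(s,s)\leq2\,\Gamma_{(\lambda)}(s,s)\,.
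\]
The last inequality follows from Fact~\ref{fact:grounded} if $\lambda'=\lambda/2$, and from Fact~\ref{fact:green}(a) if $\lambda'=0$.

We group the vertices into $O(\log n)$ classes according to their current estimates. In the class where $\gamma_s\in[2^i,2^{i+1})$, the new diagonal entries lie in $[\Delta/6,\Delta]$ for $\Delta=5\cdot2^i$. Applying Lemma~\ref{lem:scale} to each class thus gives the new entries with relative error at most $1/10$. In total we apply that lemma $O(\log^2n)$ times. \qed

\appendix

\section{Deferred Proofs from Section~\ref{sec:prelim}}\label{sec:aux}

\begin{proof}[Proof of Fact~\ref{fact:green}]
The identities in (a) and (b) follow from the strong Markov property, applied at the first visit to $s$ and to $C\cup F$ respectively. Identity (c) sums over the last step before the walk enters $C$. In (d), both sides vanish on $C$ and have the same image under $\LL$ on $V\setminus C$. They are equal because $\LL_{UU}$ is invertible.

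For the bounds in (a), a walk from $s$ visits $s$ at least once, so $\Gamma^C(s,s)\geq1/\deg(s)\geq1/(nW)$. Now let $\yy=\GG^C\onev_s$, so that $y_s=\yy^\top\LL\yy$. There is a path from $s$ to $C$ with fewer than $n$ arcs, each of weight at least $1$. By (\ref{eq:energy}) and the Cauchy-Schwarz inequality along this path, $y_s\geq y_s^2/(2n)$. Hence $y_s\leq2n$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:grounded}]
Let $\widehat G$ be obtained by contracting $V\setminus U$ to one vertex $\hat z$, and then adding two opposite arcs of weight $\mu_v$ between $\hat z$ and each $v\in U$ with $\mu_v>0$. This graph is Eulerian and strongly connected, and $\MM^{-1}$ is its Green's function for the terminal set $\{\hat z\}$. So $\MM^{-1}$ is nonnegative. By the identity in Fact~\ref{fact:green}(a), each of its columns is largest on the diagonal. Monotonicity follows from the identity $\MM^{-1}-\MM'^{-1}=\MM^{-1}(\MM'-\MM)\MM'^{-1}$. The last two inequalities follow from $\MM\onev\geq\vmu$ and $\onev^\top\MM\geq\vmu^\top$.
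\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:solve}]
We use the following result of~\cite[Theorem 1.1]{KMP22}; the undirected case is due to~\cite{CGL20}. Let $\widehat\LL$ be the Laplacian of a strongly connected Eulerian graph with $m$ arcs, and with polynomially bounded weights and condition number. Given a demand $\dd$ and $\zeta\in(0,1)$, a deterministic algorithm computes in time $m^{1+o(1)}\log(1/\zeta)$ a vector $\yy$ with $\|\yy-\widehat\LL^+\dd\|\leq\zeta\|\widehat\LL^+\dd\|$, where $\|\vv\|^2=\vv^\top\widehat\LL\vv$.

We apply it to the graph $\widehat G$ from the previous proof, or to its reverse. We attach leaves to $\hat z$ if necessary, so that the graph has $n$ vertices. We extend $\bb$ to a demand $\dd$ by placing $-\langle\onev,\bb\rangle$ on $\hat z$. The desired vector is obtained by shifting $\widehat\LL^+\dd$ to vanish at $\hat z$ and restricting it to $U$. By (\ref{eq:energy}) and connectivity, $\|\vv\|$ is within a polynomial factor of $\osc(\vv)$. This bounds the condition number, and shows that $\zeta=1/\poly(n)$ gives the required entrywise accuracy.
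\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hash}]
Let $q$ be the smallest power of two that is at least $\delta^{-1}\log_2n$. We assign to the vertices distinct polynomials $f_v$ over $\mathbb{F}_q$, with coefficients in $\{0,1\}$ and degree at most $\log_2n$. Each $a\in\mathbb{F}_q$ defines the coloring $v\mapsto f_v(a)$. Two distinct polynomials agree on at most $\log_2n\leq\delta q$ points, which proves the first claim.

Composing the colorings with all $q$ of the $\mathbb{F}_2$-linear maps $\mathbb{F}_q\to\mathbb{F}_2$ gives the bipartitions. Exactly half of these maps separate any two distinct colors, which proves the second claim.

Finally, let the entry of $\PPhi$ in row $(a,b)$ and column $v$ be $q^{-1/2}$ if $f_v(a)=b$, and $0$ otherwise. Then $\PPhi^\top\PPhi$ has unit diagonal and off-diagonal entries in $[0,\delta]$, which implies (\ref{eq:sketch}).
\end{proof}

\end{document}
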